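\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\1}{\mathds{1}}
\newcommand{\TF}{\mathrm{TF}}
\newcommand{\dG}{d\Gamma}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\begin{document}
\title{Shell oscillations in the ground state energy of heavy atoms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study neutral atoms in many-body Schr\"odinger theory. We determine the term that follows the Thomas-Fermi, Scott and Dirac-Schwinger terms in the ground state energy. It has order $Z^{3/2}$ and oscillates almost periodically in $Z^{1/3}$. The same term appears in the Hartree-Fock and reduced Hartree-Fock models.
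\end{abstract}
\maketitle

\section{Introduction}
Let $Z$ be a positive integer and $q$ the number of spin states. A neutral atom is described by the Hamiltonian
\[
\sum_{i=1}^Z\left(-\frac12\Delta_i-\frac{Z}{|x_i|}\right)+\sum_{i<j}\frac1{|x_i-x_j|}
\quad\text{on }\bigwedge^Z L^2(\R^3;\mathbb C^q),
\]
whose ground state energy we call $E(Z)$. Restricting to Slater determinants gives the Hartree-Fock energy $E^\mathrm{HF}(Z)$. The reduced Hartree-Fock (RHF) energy $E^\mathrm{RHF}(Z)$ is the minimum of
\[
\tr\left[\left(-\frac12\Delta-\frac Z{|x|}\right)\gamma\right]+D[\rho_\gamma],
\qquad D[\rho]=\frac12\iint\frac{\rho(x)\rho(x')}{|x-x'|}\,dx\,dx',
\]
over $0\le\gamma\le1$ with $\tr\gamma=Z$.

For large $Z$ these models are understood by comparison with Thomas-Fermi (TF) theory. One outcome of this comparison is the uniform bound on the excess charge. It was proved for RHF and Hartree-Fock atoms by Solovej \cite{Sol91,Sol03}, for RHF molecules by Goto \cite{Goto}, and recently in Schr\"odinger theory \cite{OpenAI}. Another is the expansion
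\begin{equation}\label{known}
E(Z)=-c_\TF Z^{7/3}+\frac q4Z^2-c_\mathrm{DS}Z^{5/3}+O(Z^{5/3-a})
\end{equation}
with a small $a>0$. The first term is due to Lieb and Simon \cite{LS}, the second to Hughes \cite{Hughes} and Siedentop and Weikard \cite{SW}, and the third to Fefferman and Seco \cite{FS}; see also \cite{Bach,GS}.

None of these results sees the shells of the atom. Englert and Schwinger \cite{ES} predicted that the filling of shells makes the next correction to \eqref{known} oscillate in $Z^{1/3}$. C\'ordoba, Fefferman and Seco \cite{CFS} proposed an explicit sum for this correction and showed that the sum has order $Z^{3/2}$. To our knowledge it has not been shown to describe $E(Z)$, or the energy of any self-consistent quantum model; see \cite{Sol16,Englert} for accounts of the expansion. Periodicity in $Z^{1/3}$ has been proved for the one-body operator with the TF potential by Bjerg and Solovej \cite{BS}.

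Let $\varphi^\TF$ be the TF potential of the neutral atom. For $\ell=0,1,\dots$ put
\[
S_\ell=\frac1\pi\int\left(2\varphi^\TF-\frac{(\ell+\frac12)^2}{r^2}\right)^{1/2}dr,\qquad
T_\ell=\int\left(2\varphi^\TF-\frac{(\ell+\frac12)^2}{r^2}\right)^{-1/2}dr,
\]
where the integrals run over the interval on which the bracket is positive. Summing over those $\ell$ for which this interval is not empty, we define
\[
\Psi(Z)=\frac{\pi q}2\sum_\ell\frac{2\ell+1}{T_\ell}\left(\operatorname{dist}(S_\ell,\mathbb Z)^2-\frac1{12}\right).
\]
Apart from units and the use of $(\ell+\frac12)^2$ for $\ell(\ell+1)$, this is the sum of \cite{CFS}. Our main result is the following.

\begin{theorem}[Shell correction]\label{main}
For every $\epsilon>0$,
\[
E(Z)=-c_\TF Z^{7/3}+\frac q4Z^2-c_\mathrm{DS}Z^{5/3}+\Psi(Z)+O(Z^{31/21+\epsilon}).
\]
The same formula holds for $E^\mathrm{HF}(Z)$. It holds for $E^\mathrm{RHF}(Z)$ with a different coefficient of $Z^{5/3}$, and the RHF density satisfies $D[\rho^\mathrm{RHF}-\rho^\TF]\le C_\epsilon Z^{31/21+\epsilon}$.
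\end{theorem}

Since $31/21<3/2$, the remainder is of lower order than $\Psi$.

\begin{corollary}\label{cor}
There is an almost periodic function $\mathcal A\not\equiv0$ of mean zero such that
\[
E(Z)=-c_\TF Z^{7/3}+\frac q4Z^2-c_\mathrm{DS}Z^{5/3}+Z^{3/2}\mathcal A(Z^{1/3})+o(Z^{3/2}).
\]
In particular, the optimal exponent in \eqref{known} is $a=1/6$, and the remainder there changes sign infinitely often.
\end{corollary}

\begin{remark}
The frequencies of $\mathcal A$ are the actions of the closed zero-energy orbits in the TF potential; see \eqref{series}. This description of $\Psi$ goes back to \cite{CFS}, and we rederive it in the form we need. We do not expect $31/21$ to be optimal, since \cite{ES} predicts further terms of order $Z^{4/3}$. For comparison, the initial step of \cite{Goto} uses $D[\rho^\mathrm{RHF}-\rho^\TF]\le CZ^{25/11}$.
\end{remark}

The proof has three ingredients:
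\begin{enumerate}
\item A second-order Bohr-Sommerfeld rule which is uniform down to the Coulomb singularity.
\item An estimate showing that the density of the filled shells differs from $\rho^\TF$ by $o(Z^{3/2})$ in Coulomb energy.
\item A bound $o(Z^{3/2})$ on the correlation energy.
\end{enumerate}
For the first, we follow each eigenvalue from the hydrogen limit and control its motion by the classical hypervirial identities. For the second, we combine a pointwise Weyl law at high frequencies with cancellation between angular momenta at low frequencies. Exponential sums were used for this problem in \cite{FS,CFS}. For the third, we decompose the Coulomb potential as in \cite{FdL,Bach,GS} and complete a square with particle-hole operators, which are familiar from the Fermi gas \cite{HPR}.

\section*{Outline}
Section 2 contains the pointwise Weyl law. Section 3 treats the classical orbits, and Section 4 quantizes them. In Section 5 we sum over the shells. Exchange and correlation are estimated in Section 6, after which we prove Theorem \ref{main} and Corollary \ref{cor}.

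\section*{Conventions}
Let $y$ solve $y''=r^{-1/2}y^{3/2}$ with $y(0)=1$ and $y(\infty)=0$, and put $V=y(r)/r$, $r=|x|$. We recall (see \cite{LS,Lieb}) that $y$ is decreasing, convex and smooth in $\sqrt r$, that $y=1-Br+O(r^{3/2})$, that $r^3y$ increases to $144$, and that $ry'/y\to-3$. Hence $V\asymp\min(r^{-1},r^{-4})$, $|r^j\partial_r^jV|\le C_jV$ and $0\le1/r-V\le B$.

Put $h=(3\pi Z/2q)^{-1/3}$, which we assume small. From now on lengths are measured in units of $(2Zh^2)^{-1}$ and energies in units of $2Z^2h^2$. The error allowed in Theorem \ref{main} is then $O(h^{-3/7-\epsilon})$. The Hamiltonian becomes
\begin{equation}\label{split}
\dG(H)-Z^{-1}D[\rho^\TF]+Z^{-1}\mathcal W,\qquad H=-h^2\Delta-V,
\end{equation}
where $\dG(A)=\sum_iA_i$, $\rho^\TF=qk^3/6\pi^2$ with $k=\sqrt V/h$, and
\[
\mathcal W=\sum_{i<j}|x_i-x_j|^{-1}-\dG(\rho^\TF\star|x|^{-1})+D[\rho^\TF].
\]
Our reference state is
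\[
P=\1(H<-\mu),\qquad Q=1-P,\qquad\mu=h^{8/5}.
\]
The small shift $\mu$ will ensure that $\tr P\le Z$. Constants may depend on $q$ and on the small number $\epsilon$. We use the Lieb-Thirring and Lieb-Oxford inequalities as in \cite{LSei}. The first gives $\|\rho\|_{5/3}\le Ch^{-3}$ both for $\rho_P$ and for the ground state density.

\section{Pointwise Weyl law}
Let $P_\sigma(x,x')$ be the kernel of $\1(H<\sigma)$ without spin, and let $P^0_a(x-x')$ be the kernel of $\1(-h^2\Delta<a)$. The local semiclassical parameter is
\[
\hbar(x)=(|x|k(x))^{-1}\asymp h\max(r^{-1/2},r).
\]

\begin{lemma}\label{weyl}
If $h^2\le|x|\le h^{-1}$, $|x-x'|\le c|x|$ and $|\sigma|\le V(x)/2$, then
\[
|P_\sigma(x,x')-P^0_{V(x)+\sigma}(x-x')|\le C\hbar(x)^{1-\epsilon}k(x)^3 .
\]
\end{lemma}

\begin{proof}
We use a Hadamard parametrix and a Tauberian argument of Pleijel type. Take $x$ as origin and $|x|$, $V(x)$ as units. Then $H-\sigma$ becomes $-\hbar^2\Delta-v(s)$, where $v(0)\asymp1$ and all derivatives of $v$ are bounded on $|s|\le1/2$. For $\tau\ge\eta=\hbar^{1-\epsilon}$ let $G_\tau$ be its resolvent kernel at $i\tau$, and let $G^0_\tau$ be the kernel for the constant potential $v(0)$. Put $p=(v(0)+i\tau)^{1/2}$, $l=\hbar|p|/\tau$ and
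\[
\Gamma(s)=\zeta(s)\frac{e^{ip|s|u(s)/\hbar}}{4\pi\hbar^2|s|},\qquad u=1+u_1+\dots+u_M .
\]
Here $\zeta$ cuts off to a small fixed ball. The $u_j$ are homogeneous polynomials of degree $j$ such that
\[
u^2+2u\,s\cdot\nabla u+|s|^2|\nabla u|^2=1+p^{-2}\big(v(s)-v(0)+O(|s|^{M+1})\big).
\]
They are found recursively, because $u_j$ enters in degree $j$ as $2(j+1)u_j$. Their coefficients are real polynomials in $p^{-2}$ without constant term. Thus $\operatorname{Im}(pu)\ge c\operatorname{Im}p$ and $|\Gamma|\le C\hbar^{-2}|s|^{-1}e^{-c|s|/l}$. Where $\zeta=1$,
\[
(-\hbar^2\Delta-v-i\tau)\Gamma=\delta+\big(O(|s|^{M+1})-i\hbar p|s|\Delta u\big)\Gamma .
\]
As $l\le C\hbar^\epsilon$, for large $M$ the remainder, including the cutoff terms, has $L^2$ norm at most $C\tau^{-1}l^{1/2}$. The resolvent has norm at most $1/\tau$. The same construction works around any nearby point $s$, so we obtain
\[
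\|G_\tau(\cdot,s)\|_2^2\le C\hbar^{-3}|p|/\tau,\qquad|G_\tau(s,0)-\Gamma(s)|\le C\hbar^{-1}|p|\tau^{-2}.
\]
Moreover $|\Gamma(s)-G^0_\tau(s,0)|\le C\hbar^{-3}|s||p|^{-1}e^{-c|s|/l}$. It follows that
\[
\eta|G_\eta-G_\eta^0|(s,0)+\int_\eta^\infty|G_\tau-G^0_\tau|(s,0)\,d\tau\le C\hbar^{-2}.
\]
For real $E$ we have
\[
\1(E<0)=\frac12-\frac1\pi\operatorname{Re}\left(\frac\eta{E-i\eta}+\int_\eta^\infty\frac{d\tau}{E-i\tau}\right)+O\left(\frac{\eta^2}{E^2+\eta^2}\right).
\]
Apply this to both operators and take kernels at $(s,0)$ with $s\ne0$. By the Schwarz inequality the last term contributes at most $C\eta^2\|G_\eta(\cdot,s)\|_2\|G_\eta(\cdot,0)\|_2\le C\eta\hbar^{-3}$, and likewise for $G^0$. The case $s=0$ follows by continuity.
\end{proof}

\section{Classical orbits}
In Sections 3--5 we write $t=\log r$, and a dot denotes $\partial_t$. Put $W=ry\asymp\min(r,r^{-2})$ and $\omega=W^{-1/2}$. For $E\le0$ and $\lambda>0$ let
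\[
R=W+Er^2-\lambda^2=W(1-U),\qquad U=|E|/V+\lambda^2/W .
\]
The function $a=-ry'/y$ satisfies $\dot a=a+a^2-(r^3y)^{1/2}$, so $\ddot a\le(1+2a)\dot a$. If $\dot a\le0$ somewhere, then $\dot a\le 0$ from there on. Since $a\le3$ and $a\to3$, this would force $y=144r^{-3}$. Hence $\dot a>0$. The logarithmic derivatives of $1/V$ and $1/W$ are $1+a$ and $a-1$, and therefore
\begin{equation}\label{convex}
\ddot U\ge cU,\qquad|\partial_t^jU|\le C_jU .
\end{equation}

We call $(E,\lambda)$ an \emph{orbit} if $w^2=1-\min U\ge0$. Then $\{U\le1\}$ is an interval $[t_-,t_+]$. Put $r_\pm=e^{t_\pm}$ and $\alpha=W(r_+)^{1/2}$. From $U(t_\pm)=1$ and $\pm\dot U(t_\pm)\ge0$ we get
\[
r_-\asymp\lambda^2,\qquad\lambda\le\alpha,\qquad V(r_+)\asymp|E|+\lambda^4 .
\]
An orbit is \emph{inner} if $r_+\le1$, in which case $r_+\asymp\alpha^2$. Otherwise it is \emph{outer}, and $r_+\asymp1/\alpha$.

A function of the orbit is a \emph{symbol of size $m$} if it stays $O(m)$ under any number of the derivatives $\lambda\partial_\lambda$ and $(|E|+\lambda^4)\partial_E$. On $\mathcal J=[t_--1,t_++1]$ all these derivatives of $U$, together with their $t$-derivatives, are bounded.

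Let $m(t)>0$ change by bounded factors on unit intervals of $\mathcal J$. We write $\phi\prec m$ if $\phi(t;E,\lambda)$ and all the derivatives just mentioned are $O(m(t))$ on $\mathcal J$, are $O(m(t_-)r/r_-)$ to its left, and are $O(m(t_+)(r/r_+)^C)$ to its right. We set
\[
I(\phi)=\int_{t_-}^{t_+}\frac{\phi\,dt}{\sqrt R},\qquad N_t(m)=\int_{\mathcal J\cap(-\infty,t+1]}m\omega,\qquad N(m)=\int_{\mathcal J}m\omega .
\]

\begin{lemma}\label{classical}
Let $\phi\prec m$.
\begin{enumerate}
\item[(i)] $I(\phi)$ is a symbol of size $N(m)$. If $\phi$ does not depend on $\lambda$, then $\lambda\partial_\lambda I(\phi)$ is a symbol of size $N(\lambda^2\omega^2m)$.
\item[(ii)] If $I(\phi)=0$, then $4R\dot g+2\dot Rg=\phi$ has a unique smooth solution on $\R$, and $\dddot g\prec\omega N_t(m)$.
\item[(iii)] Suppose that only three $t$-derivatives of $\phi$ are bounded by $m$. Then the bound on $\dddot g$ itself holds with an extra factor $w^{-1}$. If $\phi$ does not depend on the orbit, the first and second derivatives of $I(\phi)$ are $O(N(m))$ and $O(w^{-1}N(m))$. If only the local $W^{1,3}$ norms of $\phi$ are bounded by $m$, the first derivatives are $O(w^{-4/3}N(m))$.
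\end{enumerate}
\end{lemma}

\begin{proof}
With $\psi=\omega\phi$ and $G=g/\omega$ we have $I(\phi)=\int\psi(1-U)^{-1/2}$, and the equation reads
\[
4\sqrt{1-U}\,\partial_t\big(\sqrt{1-U}\,G\big)=\psi .
\]

\emph{Case 1: $w\ge c$.} By \eqref{convex}, $|\dot U(t_\pm)|\asymp1$, and $|1-U|\ge c$ at a fixed distance from $t_\pm$. There we differentiate under the integral sign, and $G=\frac14(1-U)^{-1/2}\int_{t_-}^t\psi(1-U)^{-1/2}$. Near $t_\pm$ we use the variable $s=1-U$. With $\tilde\psi=\psi\,\partial_st$ the integrand is $\pm\tilde\psi(s)s^{-1/2}$, and
\[
G=\frac14\int_0^1\tilde\psi(\theta s)\theta^{-1/2}d\theta .
\]
At $t_+$ this formula uses $I(\phi)=0$. All assertions on $\mathcal J$ follow, with no loss of derivatives. For the second part of (i) we use $\lambda\partial_\lambda U=2\lambda^2\omega^2$.

\emph{Case 2: $w\le c$.} Now $\mathcal J$ has bounded length and $\lambda\omega\asymp1$ on it. By \eqref{convex} there is a coordinate $s$ with uniformly bounded derivatives such that $1-U=w^2-s^2$. Then $I(\phi)=\int_0^\pi\tilde\psi(w\cos\theta)\,d\theta$, and $w^2$ is a symbol of size $1$. For fixed $\tilde\psi$,
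\[
\partial_{w^2}I=\frac1{2w}\int_0^\pi\tilde\psi'(w\cos\theta)\cos\theta\,d\theta=\frac12\int_0^\pi\tilde\psi''(w\cos\theta)\sin^2\theta\,d\theta .
\]
Iterating this gives the bounds on $I$. The $W^{1,3}$ bound follows from the first expression by H\"older's inequality.

The equation becomes $4(w^2-s^2)G'-4sG=\tilde\psi$. If $\tilde\psi$ is a polynomial with $I=0$, then $G$ is a polynomial with bounded coefficients. If $I=0$ and $|\partial_s^j\tilde\psi|\le(w+|s|)^{n-j}$ for $j\le n$, where $n\ge1$, we rescale $s$ by $w$. The formulas of Case 1 then give $|\partial_s^jG|\le C(w+|s|)^{n-1-j}$. Subtracting a Taylor polynomial and a constant, we conclude that
\[
\|G\|_{C^{n-1}}+w\|G\|_{C^n}\le C\|\tilde\psi\|_{C^n}.
\]
Derivatives of $G$ with respect to the orbit satisfy equations of the same form.

Finally, outside $\mathcal J$ we have $-R\asymp\lambda^2+|E|r^2$ and
\[
g=-\tfrac14(-R)^{-1/2}\int_{t_\pm}^t\phi\,(-R)^{-1/2}.
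\]
On the right this grows at most like a power of $r/r_+$. On the left $\dot R=O(r)$, so $g$ is a constant plus a term of relative size $r/r_-$. Uniqueness holds because $|R|^{-1/2}$ is singular at $t_\pm$.
\end{proof}

The radial action $S(E,\lambda)=\pi^{-1}\int R_+^{1/2}dt$ satisfies
\[
S_E=\frac{I(r^2)}{2\pi}\asymp\frac{r_+^2}\alpha,\qquad-S_\lambda=\frac{\lambda I(1)}\pi\asymp1,
\]
and these derivatives are symbols of the stated sizes. Let $S_0(\lambda)=S(0,\lambda)$ for $0<\lambda\le\lambda_c=\max\sqrt W$. We use $\nu=S(E,\lambda)$ and $\lambda$ as coordinates on the set of orbits, which becomes
\[
\Omega=\{(\nu,\lambda):0<\lambda\le\lambda_c,\ 0\le\nu\le S_0(\lambda)\}.
\]
The energy is then a function $\E(\nu,\lambda)$, and the symbol derivatives can be replaced by $\alpha\partial_\nu$ and $\lambda\partial_\lambda$. Put
\[
\alpha_0=\nu+\lambda,\qquad\alpha_1=S_0(0)-\nu .
\]
On inner orbits $\alpha\asymp\alpha_0$ and $\alpha_1\asymp1$. On outer orbits $\alpha_0\asymp1$, and integrating $S_\lambda$ and $S_E\asymp(|E|+\lambda^4)^{-3/4}$ gives $\alpha\asymp\alpha_1$. Altogether
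\begin{equation}\label{sizes}
\alpha\asymp\alpha_0\alpha_1,\qquad r_+\asymp\frac{\alpha_0^2}{\alpha_1},\qquad
\E_\nu\asymp\E_\lambda\asymp\frac{\alpha_1^3}{\alpha_0^3},\qquad|\E|\le C\frac{\alpha_1^4}{\alpha_0^2}.
\end{equation}
For small $w$ we also have $w^2\asymp\nu/\lambda$.

We write $\langle f\rangle=I(r^2f)/I(r^2)$ for the average over an orbit. The identities $I(\dot R)=0$ and $S-\lambda S_\lambda=I(W+Er^2)/\pi$ give
\begin{equation}\label{virial}
\langle V+y'\rangle=-2\E,\qquad(\nu\partial_\nu+\lambda\partial_\lambda+2)\E=-2\langle y'\rangle .
\end{equation}

\begin{lemma}\label{deep}
Let $\mathcal R=\E+(4\alpha_0^2)^{-1}-B$. On inner orbits, $\mathcal R_\nu$ and $\mathcal R_\lambda$ are symbols of size $1$.
\end{lemma}

\begin{proof}
For the potential $1/r$ the energy is $-(4\alpha_0^2)^{-1}$, so $\mathcal R$ is bounded. By \eqref{virial},
\[
\mathcal R(p)=-2\int_0^1\theta\,\langle y'+B\rangle(\theta p)\,d\theta .
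\]
Since $y'+B=O(r^{1/2})$, Lemma \ref{classical}(i) shows that $\langle y'+B\rangle$ is a symbol of size $\alpha$. It also shows that its $\lambda$-derivative at fixed $E$ has size $\lambda/\alpha\le1$. As $S_\lambda$ has size $1$, both derivatives in the coordinates $(\nu,\lambda)$ have size $1$.
\end{proof}

\section{Quantization of the orbits}
Let $L=\ell+\frac12$ and $\lambda=hL$. An eigenfunction of $H$ with angular momentum $\ell$ has radial part $r^{-1/2}v(t)$, where
\[
h^2\ddot v+Rv=0 .
\]
We normalize it by $\int r^2v^2dt=I(r^2)$. Given $\phi$, let $g$ solve the equation in Lemma \ref{classical}(ii) with right side $\phi-r^2I(\phi)/I(r^2)$, and put $T\phi=-\dddot g$.

\begin{lemma}\label{hyper}
Let $v$ have eigenvalue $E\le-\mu$, and let $\phi\prec m$. Then
\[
\int|\phi|v^2\le CN(m),\qquad\int\phi v^2=I(\phi)+h^2\int(T\phi)v^2 .
\]
The first bound uses no derivatives of $\phi$. Both statements persist if $h$ is decreased with $\mu$ fixed.
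\end{lemma}

\begin{proof}
The normalization gives $\int v^2\le C\omega(t_+)$ on bounded neighbourhoods of $t_+$. To the right of $\mathcal J$ we have $-R\ge c(\lambda^2+|E|r^2)\ge c\alpha^2$. If $r_+$ is small, this is at least $ch^2(r/r_+)^2$. Otherwise $\alpha\ge ch^{2/5}$ by \eqref{sizes}. In both cases $v$ decays faster than any fixed power of $r/r_+$ when $h$ is small.

The function $v^2$ satisfies $h^2\partial_t^3v^2+4R\partial_tv^2+2\dot Rv^2=0$, and it is $O(r^{2L})$ at $-\infty$. Multiplying by $g$ and integrating by parts gives
\[
\int(h^2\dddot g+4R\dot g+2\dot Rg)v^2=0,
\]
which is the identity in the lemma. The choice $g=1$ shows that the first identity in \eqref{virial} also holds for quantum expectations.

It remains to prove that $\int v^2\le C\omega$ on unit subintervals of $\mathcal J$, and that $\int_{-\infty}^{t_-}rv^2\le C\lambda$. If $t_+-t_-$ is bounded, the first claim is known. The second then follows because the expectation of $1/r$ is at most $2|E|+2B\le C/r_+$.

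Otherwise $U\le1/2$ on $[t_1,t_2]=[t_-+C_0,t_+-C_0]$, by \eqref{convex}. On this interval $\int h\omega\,dt\le Ch/\lambda\le C$. The Liouville-Green approximation \cite[Chapter 6]{Olver} therefore shows that $(h^2\dot v^2+Rv^2)/\sqrt R$ changes only by a bounded factor. This quantity is bounded near $t_2$, by the normalization and the equation, and hence on all of $[t_1,t_2]$. For $t\le t_1$ we have $\dot R\asymp r$, so
\[
c\int_{-\infty}^{t_1}rv^2\le\int_{-\infty}^{t_1}\dot Rv^2=(h^2\dot v^2+Rv^2)(t_1)\le C\lambda.\qedhere
\]
\end{proof}

Let $E_{n,\ell}$, $n=0,1,\dots$, be the eigenvalues of $H$ with angular momentum $\ell$, in increasing order. Put $\beta=\alpha_0^2/\alpha_1^2$.

\begin{lemma}[Bohr-Sommerfeld rule]\label{BS}
There is a symbol $\E_2$ of size $\alpha_1/\alpha_0$, independent of $h$, with the following properties. Let $p=(\nu,\lambda)=h(n+\frac12,\ell+\frac12)$.
\begin{enumerate}
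\item[(i)] If $E_{n,\ell}<-\mu$, then $p\in\Omega$, $\E(p)<-\mu/2$, and
\[
|S(E_{n,\ell},\lambda)-\nu|\le Ch^2\beta,\qquad E_{n,\ell}=\E(p)+h^2\E_2(p)+O(h^3\alpha^{-2}).
\]
\item[(ii)] If $p\in\Omega$ and $\E(p)<-2\mu$, then $E_{n,\ell}<-\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $\phi=r^2y'$. Adding a multiple of $r^2$ does not change $T\phi$. On inner orbits $r^2(y'+B)\prec\alpha r^2$, and two applications of Lemma \ref{classical}(ii) give
\[
T\phi\prec\alpha r,\qquad T^2\phi\prec\alpha .
\]
On outer orbits $\phi\prec\min(r^2,r^{-2})$, and they give
\[
T\phi\prec r,\qquad T^2\phi\prec\max(1,r^3).
\]
Thus $J=-\pi^{-1}I(T\phi)$ is a symbol of size $\beta$. By Lemma \ref{hyper} and $h\le2\lambda$,
\[
h^2\int|T^2\phi|v^2\le Ch^2\left(\frac{\alpha_0}\lambda+\alpha_1^{-4}\right)\le C(h\alpha_0+h^2\alpha_1^{-4})\le C\beta .
\]

\emph{Step 2.} Fix $n,\ell,\mu$ and replace $h$ by $h'\le h$. The eigenvalue $E(h')$ increases with $h'$. By the Feynman-Hellmann formula and the virial identity, $(h'\partial_{h'}+2)E$ is $-2$ times the expectation of $y'$. We compare this with \eqref{virial} and apply Lemma \ref{hyper} twice. As long as $E(h')\le-\mu$, the result is
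\begin{equation}\label{flow}
\frac{d}{dh'}\frac{S(E(h'),h'L)}{h'}=-\frac1\pi\int(T\phi)v^2=J+O(h'\alpha_0+h'^2\alpha_1^{-4}).
\end{equation}
The right side is evaluated at the orbit $(E(h'),h'L)$. Comparison with hydrogen shows that $S/h'\to n+\frac12$ as $h'\to0$.

Suppose $E(h)\le-\mu$. Since $\alpha_1\ge ch^{2/5}$, the right side of \eqref{flow} is $O(h^{-4/5})$. Hence the orbit at $h'=\theta h$ lies within $C\theta^2h^{6/5}$ of $\theta p$, and it has comparable values of $\alpha_0$ and $\alpha_1$. Along the ray $\theta p$ the function $\alpha_0$ increases and $\alpha_1$ decreases. Integrating \eqref{flow} again gives $|S(E,\lambda)-\nu|\le Ch^2\beta$. By \eqref{sizes} and $|E|\ge\mu$, this is much smaller than $S(E/2,\lambda)-S(E,\lambda)$. Thus $p\in\Omega$ and $\E(p)<-\mu/2$.

We may now replace $J$ in \eqref{flow} by $J(\theta p)$, with an error $O(h^2\beta^2/\alpha)$. This gives
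\[
S(E,\lambda)=\nu+h^2\int_0^1J(\theta p)\,d\theta+O(h^3\alpha_0+h^4\alpha_1^{-5}).
\]
Taylor expansion of $\E$ proves (i), with $\E_2(p)=\E_\nu(p)\int_0^1J(\theta p)\,d\theta$.

\emph{Step 3.} If $E_{n,\ell}\ge-\mu$, then $E(\theta h)=-\mu$ for some $\theta\le1$. Step 2 gives $\E(\theta p)\ge-\mu-Ch^2>-2\mu$. Since $\E$ increases along rays, (ii) follows.
\end{proof}

\section{Summing over the shells}
We need the following aperiodicity theorem, whose proof is computer-assisted.

\begin{theorem}[Fefferman and Seco \cite{FSap}]\label{aper}
The function $S_0(\lambda)=\pi^{-1}\int(y/r-\lambda^2/r^2)_+^{1/2}dr$ satisfies $S_0''\le-c<0$ on $(0,\lambda_c)$.
\end{theorem}

Van der Corput's estimate states that $|\sum_{a\le\ell\le b}e^{2\pi if(\ell)}|\le(|f'(b)-f'(a)|+2)(4\rho^{-1/2}+3)$ if $f''\le-\rho<0$; see \cite{KN}. Since $S_0'$ is bounded, it gives
\begin{equation}\label{vdC}
\Big|\sum_{\ell\in\mathcal I}e^{2\pi imS_0(hL)/h}\Big|\le C(m/h)^{1/2}\qquad(m\ge1)
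\end{equation}
for every interval $\mathcal I$ on which $hL\le\lambda_c$. By the Erd\H os-Tur\'an and Koksma inequalities \cite{KN}, every $1$-periodic function $\chi$ of bounded variation then satisfies
\begin{equation}\label{disc}
\Big|\sum_{\ell\in\mathcal I}\Big(\chi(S_0(hL)/h)-\int_0^1\chi\Big)\Big|\le Ch^{-2/3}\operatorname{Var}\chi .
\end{equation}
Let $\mathsf s(u)=\lfloor u+\frac12\rfloor-u$ and $\mathsf b(u)=\frac1{24}-\frac12\operatorname{dist}(u,\mathbb Z)^2$. Both have mean zero, and $\mathsf b'=\mathsf s$. Two integrations by parts give
\begin{multline}\label{EM}
h\sum_{0<h(n+1/2)\le X}G(h(n+\tfrac12))=\int_0^XG+h\,\mathsf s(X/h)G(X)-h^2\mathsf b(X/h)G'(X)\\
+\frac{h^2}{24}G'(0)+h^2\int_0^X\mathsf b(u/h)G''(u)\,du .
\end{multline}

Let $\Lambda$ be the set of points $h(n+\frac12,\ell+\frac12)$ in $\Omega$, and let $\Lambda'\subset\Lambda$ be the subset where $\E\ge-2\mu$. By Lemma \ref{BS}, the levels in $P$ correspond to the points of $\Lambda$ with part of $\Lambda'$ removed. Each level has multiplicity $2qL$.

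For $\lambda\ge h^{2/5}$ the strip $\E\ge-2\mu$ has width $O(\mu\lambda^{-3})$ in $\nu$, and $r_+\asymp1/\lambda$ on it. Hence \eqref{disc} gives, for $\delta\ge h^{2/5}$,
\begin{equation}\label{strip}
\sum_{\Lambda',\ \delta\le\lambda\le2\delta}2L\le C(h^{-7/5}\delta^{-1}+h^{-5/3}\delta).
\end{equation}
The part of $\Lambda'$ with $\lambda\le h^{2/5}$ has $\alpha_1\le Ch^{2/5}$ and contributes $O(h^{-9/5})$.

\begin{lemma}[Sum of the eigenvalues]\label{trace}
We have $0\le Z-\tr P\le Ch^{-9/5}$. There are constants $a_1,a_3$ such that
\[
\tr HP=a_3h^{-3}+\frac q8h^{-2}+a_1h^{-1}+\Sigma(h)+O(h^{-1/5}),
\]
where
\[
\Sigma(h)=-q\sum_{hL\le\lambda_c}2L\,\frac{h\,\mathsf b(S_0(hL)/h)}{S_E(0,hL)}=\frac{\Psi(Z)}{2Z^2h^2}.
\]
\end{lemma}

\begin{proof}
For radial $f$, integration over $\lambda$ and $E$ gives
\begin{equation}\label{phase}
qh^{-3}\iint_\Omega2\lambda\langle f\rangle\,d\nu\,d\lambda=\int f\rho^\TF .
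\end{equation}
With $f=1$, \eqref{disc} and \eqref{EM} yield $q\sum_\Lambda2L=Z+O(h^{-5/3})$. The levels missing from $P$ have total multiplicity at most $Ch^{-9/5}$, by \eqref{strip}. Their multiplicity is also at least $ch^{-9/5}$, since they include all points with $\alpha_1\le ch^{2/5}$. This proves the first claim.

By Lemma \ref{BS} and $\iint_\Omega\lambda\alpha^{-2}<\infty$,
\[
\tr HP=q\sum_\Lambda2L(\E+h^2\E_2)+O(1+\mu h^{-9/5}).
\]
The function $\lambda\E_2$ is bounded and has integrable gradient. Its Riemann sum therefore contributes a multiple of $h^{-1}$, up to $O(1)$.

Next write $-\E=\mathcal C(\alpha_0)+A$, where $\mathcal C(m)=(\frac1{4m^2}-B)\zeta(m)$ and $\zeta$ is a smooth even cutoff with small support that equals $1$ near $0$. The function $m^2\mathcal C(m)$ is smooth and even, so Poisson summation gives
\[
\sum_\Lambda2L\,\mathcal C=\sum_{j\ge1}j^2\mathcal C(hj)=h^{-3}\iint_\Omega2\lambda\,\mathcal C-\frac1{8h^2}+O(1).
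\]
By Lemma \ref{deep} and \eqref{sizes}, the derivatives of $A$ of order $j\ge1$ are $O(\lambda^{1-j})$. On the line $\nu=S_0(\lambda)$ we have $A=0$ and $A_\nu=-1/S_E$. Apply \eqref{EM} in $\nu$ and integrate its last term by parts once more. With $\Phi(\lambda)=\int_0^{S_0(\lambda)}A\,d\nu$ we obtain
\[
\sum_nA=h^{-1}\Phi(\lambda)+\frac h{24}A_\nu(0,\lambda)+\frac{h\,\mathsf b(S_0/h)}{S_E(0,\lambda)}+O(h^2\lambda^{-2}).
\]
We multiply by $2L$ and sum over $\ell$. The error sums to $O(|\log h|)$, and the third term produces $\Sigma$. The second term gives a multiple of $h^{-1}$ up to $O(1)$, because $\lambda A_\nu(0,\lambda)$ is Lipschitz. Finally, $\Phi(\lambda_c)=\Phi'(\lambda_c)=0$ and $|\Phi^{(j)}|\le C\lambda^{1-j}$ for $1\le j\le3$. Thus \eqref{EM}, applied to $2\lambda\Phi$, gives
\[
h^{-1}\sum_\ell2L\Phi(hL)=h^{-3}\int2\lambda\Phi+\frac{\Phi(0)}{12h}+O(|\log h|).
\]
The relation between $\Sigma$ and $\Psi$ is the change of units.
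\end{proof}

\begin{lemma}[Coulomb estimate]\label{coulomb}
We have $Z^{-1}D[\rho_P-\rho^\TF]\le Ch^{-3/7-\epsilon}$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $f$ be radial and vanish for $r\ge Cr_0$. With norms taken in the variable $t$, put $M_1=\|f\|_{C^3}$ and $M_2=\|f\|_\infty+\|\dot f\|_{L^3}$. We claim that
\begin{equation}\label{test}
\Big|\int f(\rho_P-\rho^\TF)\Big|\le C\sqrt{r_0}\,\big(h^{-1}|\log h|M_1+h^{-5/3}M_2\big).
\end{equation}
Let $F=\langle f\rangle$ and $\mathsf F=\min(1,r_0/r_+)$. We use Lemma \ref{classical} with $m=r\min(r,r_0)$, for which $N(m)\le C\mathsf FI(r^2)$. It gives $|F|\le C\mathsf F\|f\|_\infty$ and
\[
|F_\nu|\le C\alpha^{-1}\mathsf FM_1,\qquad|F_\lambda|\le C\lambda^{-1}\mathsf FM_1,\qquad|\nabla^2F|\le C\lambda^{-2}w^{-1}\mathsf FM_1 .
\]
We have $\mathsf F\le C\min(1,r_0/\alpha_0^2)$ and $w^{-1}\le C(1+\sqrt{\lambda/\nu})$. Hence, for every $\lambda$,
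\begin{equation}\label{Fsum}
\int w^{-1}\mathsf F\,d\nu+h\sum_nw^{-1}\mathsf F\le C\sqrt{r_0}.
\end{equation}

Since $\int_{\mathcal J}\omega^2\le C\lambda^{-2}$, Lemmas \ref{classical}(iii) and \ref{hyper} compare the expectation of $f$ in a level of $P$ with $F$ at the orbit $(E_{n,\ell},\lambda)$. The difference is at most $Ch^2\lambda^{-2}w^{-1}\mathsf FM_1$. By Lemma \ref{BS}, moving from this orbit to the lattice point changes $F$ by at most $Ch^2\beta\alpha^{-1}\mathsf FM_1$. Summed with weight $2L$, both errors are $O(\sqrt{r_0}\,h^{-1}|\log h|M_1)$, by \eqref{Fsum} and \eqref{sizes}. By \eqref{strip} and $\mathsf F\le\sqrt{r_0/r_+}$, the set $\Lambda'$ contributes $O(\sqrt{r_0}\,h^{-5/3}\|f\|_\infty)$.

It remains to evaluate $q\sum_\Lambda2LF$. We apply \eqref{EM} in $\nu$, and then in $\lambda$, estimating the first cell $\lambda\le h$ directly. By \eqref{Fsum}, the terms with derivatives of $F$ are again $O(\sqrt{r_0}\,h^{-1}|\log h|M_1)$. The main term is \eqref{phase}. The only other term is
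\[
q\sum_\ell2L\,\mathsf s(S_0/h)\,F(S_0(\lambda),\lambda).
\]
On the line $E=0$ we have $\mathsf F\le C\sqrt{r_0}$ and $w^2\asymp\lambda_c-\lambda$. By Lemma \ref{classical}(iii), the total variation of $\lambda F$ on this line is at most $C\sqrt{r_0}M_2$. Partial summation and \eqref{disc} now prove \eqref{test}.

\emph{Step 2.} Put $z(r)=\int_{|x|\le r}(\rho_P-\rho^\TF)$, so that $2D[\rho_P-\rho^\TF]=\int z^2r^{-2}dr$. Consider a unit interval of $t$ on which $r\asymp r_0$, where $Ch^2\le r_0\le Ch^{-3/8}$. Let $z_K$ be $z$ mollified in $t$ at scale $1/K$, with $K=h^{-2/7}$. Lemma \ref{weyl} gives $|\dot z|\le Ch^{-2-\epsilon}\min(1,r_0)$, and hence
\[
|z-z_K|\le Ch^{-12/7-\epsilon}\sqrt{r_0}.
\]
Testing $z_K$ against a normalized $L^2$ function on the interval gives the left side of \eqref{test}. The corresponding $f$ is a primitive of the mollified function, so $M_1\le CK^{5/2}$ and $M_2\le CK^{1/6}$. Therefore
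\[
\|z\|_{L^2(dt)}\le Ch^{-12/7-\epsilon}\sqrt{r_0}
\]
on the interval, which contributes $O(h^{-24/7-2\epsilon})$ to $D$. There are $O(|\log h|)$ such intervals.

For $r\le Ch^2$, the $L^{5/3}$ bound gives $|z|\le Ch^{-3}r^{6/5}$, which contributes $O(h^{-16/5})$. For the outer region choose $r_*\asymp h^{-3/8}$ with $|z(r_*)|\le Ch^{-12/7-\epsilon}\sqrt{r_*}$. Since $\tr P\le Z$, for $r\ge r_*$ we have
\[
|z(r)|\le|z(r_*)|+\int_{|x|>r_*}\rho^\TF\le|z(r_*)|+Ch^{-15/8}.
\]
This contributes $O(h^{-24/7-2\epsilon}+h^{-27/8})$. Dividing by $Z\asymp h^{-3}$ and renaming $\epsilon$ completes the proof.
\end{proof}

\section{Exchange and correlation}
Write $P_x=P^0_{V(x)}$. It satisfies $|P_x(s)|\le Ck^3(1+k|s|)^{-2}$ and $q\int P_x^2=\rho^\TF(x)$. The Dirac exchange energy is
\[
X=\frac q2\iint\frac{P_x(x-x')^2}{|x-x'|}\,dx\,dx'=\mathrm{const}\int k^4,
\]
so $Z^{-1}X$ is a constant multiple of $h^{-1}$. This section is devoted to the following result.

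\begin{theorem}\label{reduction}
The ground state energy of \eqref{split} equals
\[
\tr HP-Z^{-1}D[\rho^\TF]-Z^{-1}X+O(h^{-3/7-\epsilon}).
\]
\end{theorem}

We put
\[
\kappa(x)=\min\{1,\ h^{1-\epsilon}\max(r^{-1/2},r^{7/2})\},\qquad\mathcal Z=\{\kappa<1\}=\{r_\mathrm{in}<r<r_\mathrm{out}\},
\]
where $r_\mathrm{in}=h^{2-2\epsilon}$ and $r_\mathrm{out}=h^{-2(1-\epsilon)/7}$. Then
\begin{equation}\label{err}
Z^{-1}\int k^4\kappa^{2/3}\le Ch^{-1/3-\epsilon}.
\end{equation}
Near $\mathcal Z$ we have $\hbar^{1-\epsilon}+\mu/V\le C\kappa$. Lemma \ref{weyl} therefore gives
\begin{equation}\label{kernel}
|P_{-\mu}(x,x')-P_x(x-x')|\le C\kappa k^3\qquad(|x-x'|\le c|x|).
\end{equation}
Let $\tilde k$ equal $k$ on $\mathcal Z$ and be continued by constants on both sides. Define
\[
\varrho_0=\kappa^{1/3}/\tilde k,\qquad\varrho_1=\kappa^{-1/3}/\tilde k .
\]
On $\mathcal Z$ we have $\varrho_1\le C\hbar^{2/3}|x|=o(|x|)$. Thus both radii change only by bounded factors over distances of order $\varrho_1$.

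\subsection*{Upper bound}
The energy does not increase with the number of electrons, and $\tr P\le Z$. We may therefore use the Slater determinant with density matrix $P$. In this state
\[
\langle\mathcal W\rangle=D[\rho_P-\rho^\TF]-\frac q2\iint\frac{P_{-\mu}(x,x')^2}{|x-x'|}.
\]
Restrict the last integral to $x\in\mathcal Z$ and $|x-x'|\le\varrho_1(x)$. By \eqref{kernel}, the exchange term is at least $X-C\int k^4\kappa^{2/3}$. Lemma \ref{coulomb} and \eqref{err} give the upper bound.

\subsection*{Lower bound}
Let $\psi$ be a ground state with one-body density matrix $\gamma$, and let $\langle\cdot\rangle$ denote its expectations. Put $\xi=Q\gamma Q+P(1-\gamma)P$. Then
\begin{equation}\label{excit}
\tr H\gamma=\tr HP+\mathcal X-\mu(Z-\tr P),\qquad\mathcal X=\tr|H+\mu|\xi\ge0,
\end{equation}
and $\mu(Z-\tr P)\le Ch^{-1/5}$. The Lieb-Oxford inequality gives $\langle\mathcal W\rangle\ge-C\int\rho_\gamma^{4/3}\ge-Ch^{-4}$. Together with the upper bound this implies
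\begin{equation}\label{apriori}
\mathcal X\le Ch^{-1}.
\end{equation}
It suffices to prove $Z^{-1}\langle\mathcal W\rangle\ge-Z^{-1}X-Ch^{-3/7-\epsilon}$. In the rest of the section, $\lesssim$ allows factors $|\log h|^C$.

\emph{Step 1: Local excitations.} Fix a dyadic shell meeting $\mathcal Z$. The symbols $r,V,k,\kappa$ denote values at a point of this shell. Choose energies $\eta_j=2^j\eta_0$ with $\eta_0\asymp\kappa V$, up to $\eta_{M-1}\asymp V$, small enough for Lemma \ref{weyl} to apply at $\sigma=-\mu\pm\eta_j$. Let $\Pi_0,\dots,\Pi_M$ be the spectral projections of $|H+\mu|$ onto
\[
[0,\eta_0],\quad(\eta_0,\eta_1],\quad\dots,\quad(\eta_{M-1},\infty).
\]
Write $P_j=P\Pi_j$, $Q_j=Q\Pi_j$, $P_{\le j}=\sum_{i\le j}P_i$ and $Q_{<j}=\sum_{i<j}Q_i$.

Let $\mathbb B$ be the shell itself, or a ball of radius at most $\varrho_1$ centered in it. Put
\[
n=k^3|\mathbb B|,\qquad m_j=\tr(\1_{\mathbb B}\Pi_j\xi\Pi_j),\qquad\delta^2=n^{-1}\sum_j2^j\kappa\,m_j .
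\]
By Lemma \ref{weyl},
\begin{equation}\label{window}
\tr\1_{\mathbb B}P_{\le j}+\tr\1_{\mathbb B}Q_{<j}\le Cn2^j\kappa,\qquad m_0\le Cn\kappa .
\end{equation}
Moreover $\sum_{j\ge1}\eta_{j-1}\tr\Pi_j\xi\le\mathcal X$. Hence, by \eqref{apriori}, the average of $\delta^2$ over the centers of balls of a given radius satisfies
\begin{equation}\label{average}
\overline{\delta^2}\le C\left(\kappa^2+\frac{\mathcal X}{Vk^3r^3}\right)\le C\kappa^2 .
\end{equation}
The same bound holds for $\delta^2$ when $\mathbb B$ is the shell.

\begin{lemma}\label{local}
Let $Y=\1_{\mathbb B}Y\1_{\mathbb B}$ with $\|Y\|\le1$, let $0\le\chi\le\1_{\mathbb B}$ be a function, and let $\Pi,\Pi'\in\{P,Q\}$. Then
\[
|\tr(\gamma-P)\Pi Y\Pi'|\lesssim n(\delta+\delta^2/\kappa),\qquad\|\dG(P\chi Q)\psi\|\lesssim n\delta .
\]
\end{lemma}

\begin{proof}
If $\Pi=\Pi'$, the trace is at most $\tr\1_{\mathbb B}\xi\lesssim\sum_jm_j\le n\delta^2/\kappa$. For $\Pi\ne\Pi'$ we decompose
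\[
P\gamma Q=\sum_jP_{\le j}\gamma Q_j-\sum_{j\ge1}P_j(1-\gamma)Q_{<j}.
\]
By the Schwarz inequality, $0\le\gamma\le1$ and \eqref{window}, the $j$th terms contribute at most $C(n2^j\kappa m_j)^{1/2}$. Their sum is $\lesssim n\delta$.

Decompose $P\chi Q$ in the same way. Each term has the form $A_1^*A_2$, where $(A_1,A_2)$ is $(\sqrt\chi P_{\le j},\sqrt\chi Q_j)$ or $(\sqrt\chi P_j,\sqrt\chi Q_{<j})$. For an orthonormal basis $e_i$,
\[
\dG(A_1^*A_2)=\sum_ia^*(A_1^*e_i)a(A_2^*e_i)=-\sum_ia(A_2^*e_i)a^*(A_1^*e_i),
\]
since $A_1^*e_i\perp A_2^*e_i$. Thus $\|\dG(A_1^*A_2)\psi\|^2$ is bounded both by $\|A_1\|_2^2\tr A_2\gamma A_2^*$ and by $\|A_2\|_2^2\tr A_1(1-\gamma)A_1^*$. We use the first bound for the first kind of term and the second bound for the second. Each is at most $Cn2^j\kappa m_j$.
\end{proof}

Taking $\mathbb B$ to be the shell and using \eqref{kernel}, we find
\begin{equation}\label{onebody}
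\Big|\int u(\rho_\gamma-\rho^\TF)\Big|\lesssim\kappa k^3r^3\|u\|_\infty
\end{equation}
for every function $u$ supported in the shell.

\emph{Step 2: Decomposition of the interaction.} Fix a nonzero smooth radial function $0\le\chi_0\le1$ supported in the unit ball, and let $\chi=\chi_0((\cdot-z)/\varrho)$. By scaling,
\[
|x-x'|^{-1}=\int\chi(x)\chi(x')\,d\pi,\qquad d\pi=c\varrho^{-5}d\varrho\,dz .
\]
Put $n_\chi=\int\chi\rho^\TF$, $\mathcal N=\dG(\chi)-n_\chi$ and $X_\chi=q\iint\chi(x)\chi(x')P_x(x-x')^2$. Then
\begin{equation}\label{FdL}
2(\langle\mathcal W\rangle+X)=\int\big(\langle\mathcal N^2-\dG(\chi^2)\rangle+X_\chi\big)\,d\pi .
\end{equation}

\emph{Step 3: Radii between $\varrho_0(z)$ and $\varrho_1(z)$.} These occur only for $z\in\mathcal Z$, and they have $n\le C/\kappa$. Let $A=Q\chi P$, $\mathcal B=\dG(A)$ and $\mathcal K=\mathcal B-\mathcal B^*$. Expanding $(\mathcal N-\mathcal K)^*(\mathcal N-\mathcal K)\ge0$ gives
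\[
\mathcal N^2\ge[\mathcal N,\mathcal K]-[\mathcal B^*,\mathcal B]-2\mathcal B\mathcal B^*+\mathcal B^2+\mathcal B^{*2}.
\]
By Lemma \ref{local}, $\|\mathcal B^*\psi\|\lesssim n\delta$. Also
\[
\|\mathcal B\psi\|^2=\|\mathcal B^*\psi\|^2+\tr\gamma[A^*,A]\le\|\mathcal B^*\psi\|^2+Cn .
\]
The last three terms therefore have expectation $\lesssim n^{3/2}\delta+n^2\delta^2$ in absolute value.

The two commutators and $-\dG(\chi^2)$ add up to $\dG(O)$, where
\[
O=[\chi,A-A^*]-[A^*,A]-\chi^2,\qquad\tr PO=-\tr\chi P\chi P .
\]
The operator $O$ is a finite sum of terms $\pm\Pi\chi\Pi''\chi\Pi'$ with projections from $\{P,Q\}$. So Lemma \ref{local} bounds $\tr(\gamma-P)O$. By \eqref{kernel},
\[
|\tr\chi P\chi P-X_\chi|\le C\kappa(n+n^{3/2}).
\]
Now average over $z$ with \eqref{average}. The negative part of the integrand in \eqref{FdL} has average $\lesssim\kappa(n+n^{3/2})$. In the variable $s=k\varrho$, the loss from one shell is thus
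\[
\lesssim r^3k^4\kappa\int_{c\kappa^{1/3}}^{C\kappa^{-1/3}}(s^3+s^{9/2})s^{-5}ds\le Cr^3k^4\kappa^{2/3}.
\]

\emph{Step 4: Small and large radii.} For $\varrho<\varrho_0(z)$ we use $X_\chi\ge0$ and $\mathcal N^2-\dG(\chi^2)\ge-2n_\chi\dG(\chi)$. The loss is at most $\int u_0\rho_\gamma$, where
\[
u_0(x)\le C\int_{|x'-x|\le C\varrho_0(x)}\frac{\rho^\TF(x')}{|x-x'|}\,dx' .
\]
On $\mathcal Z$ we have $u_0\le Ck\kappa^{2/3}$. By \eqref{onebody}, the loss there is $\lesssim\int k^4\kappa^{2/3}$.

For $\varrho>\varrho_1(z)$ we drop $\mathcal N^2$. We are left with $\int X_\chi\,d\pi-\int u_1\rho_\gamma$, where $u_1(x)=\int\chi(x)^2d\pi$ and both $\pi$-integrals run over this range. Every such ball containing $x$ has $\varrho\ge c\varrho_1(x)$, so $u_1\le C/\varrho_1\le C\tilde k$. On $\mathcal Z$, \eqref{onebody} lets us replace $\rho_\gamma$ by $\rho^\TF$ at a cost $\lesssim\int k^4\kappa$. Since $P_x$ is even,
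\[
\Big|q\int\chi(x')P_x(x-x')^2dx'-\chi(x)\rho^\TF(x)\Big|\le C\int\min\Big(1,\frac{|s|^2}{\varrho^2}\Big)P_x(s)^2ds\le\frac{Ck^2}\varrho .
\]
Multiplying by $\chi(x)$ and integrating, we obtain
\[
\int X_\chi\,d\pi\ge\int_{\mathcal Z}u_1\rho^\TF-C\int_{\mathcal Z}k^2\varrho_1^{-2},\qquad\text{where }k^2\varrho_1^{-2}=k^4\kappa^{2/3}.
\]

It remains to bound $Z^{-1}\int(u_0+u_1)\rho_\gamma$ outside $\mathcal Z$. For $r\ge r_\mathrm{out}$ we have $u_0+u_1\le Ck(r_\mathrm{out})\le Ch^{-3/7-\epsilon}$, and $\int\rho_\gamma=Z$. For $r\le r_\mathrm{in}$ we have $u_0+u_1\le Ch^{-2-\epsilon}$ and $\int_{r\le r_\mathrm{in}}\rho_\gamma\le Ch^{-3}r_\mathrm{in}^{6/5}$, which contributes $o(1)$. In view of \eqref{err}, this proves Theorem \ref{reduction}.\qed

\section*{Proof of Theorem \ref{main}}
Insert Lemma \ref{trace} into Theorem \ref{reduction}. The terms $Z^{-1}D[\rho^\TF]$ and $Z^{-1}X$ are constant multiples of $h^{-3}$ and $h^{-1}$. Multiplying by the energy unit $2Z^2h^2$ gives
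\[
E(Z)=c_1Z^{7/3}+\frac q4Z^2+c_2Z^{5/3}+\Psi(Z)+O(Z^{31/21+\epsilon})
\]
with constants $c_1,c_2$. We show below that $\Psi=O(Z^{3/2})$, so these constants are the ones in \eqref{known}.

The Hartree-Fock energy is also nonincreasing in the number of electrons. It therefore lies between $E(Z)$ and the energy of our trial determinant, and it has the same expansion.

In our units the RHF functional is
\[
\tr H\gamma-Z^{-1}D[\rho^\TF]+Z^{-1}D[\rho_\gamma-\rho^\TF].
\]
Its minimum is nonincreasing in the trace, so $\gamma=P$ and Lemma \ref{coulomb} give an upper bound. Identity \eqref{excit} gives the matching lower bound, with the nonnegative Coulomb term to spare. Both assertions on the RHF model follow.\qed

\section*{Proof of Corollary \ref{cor}}
Let $g(\lambda)=\lambda/S_E(0,\lambda)$, a symbol of size $\lambda^4$. The Fourier series of $\mathsf b$ gives
\[
\Sigma(h)=\frac q{\pi^2}\sum_{m\ge1}\frac{(-1)^m}{m^2}\sum_\ell g(hL)\cos\frac{2\pi mS_0(hL)}h .
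\]
By \eqref{vdC}, the inner sum is $O((m/h)^{1/2})$, and its part with $hL\le\eta$ is $O(\eta^4(m/h)^{1/2})$. Thus $\Sigma=O(h^{-1/2})$. To find the leading term we may fix $m$ and cut off a neighbourhood of $\lambda=0$.

As $\lambda\to0$, the two ends $W\sim r$ and $W\sim144r^{-2}$ contribute $1$ and $\frac12$ to $-S_0'=\lambda I(1)/\pi$. By Theorem \ref{aper}, $-S_0'$ increases from $3/2$ to some $a_c>3/2$. Call a pair of positive integers $(m,j)$ admissible if $3/2<j/m\le a_c$. For such a pair define $\lambda_{mj}$ by $-S_0'(\lambda_{mj})=j/m$, and put
\[
A_{mj}=mS_0(\lambda_{mj})+j\lambda_{mj}=\max_\lambda\,(mS_0(\lambda)+j\lambda).
\]
Poisson summation in $\ell$ and stationary phase give
\begin{equation}\label{series}
h^{1/2}\Sigma(h)=\frac q{\pi^2}\sum_{(m,j)}\frac{(-1)^{m+j}g(\lambda_{mj})}{m^{5/2}|S_0''(\lambda_{mj})|^{1/2}}\cos\left(\frac{2\pi A_{mj}}h-\frac\pi4\right)+o(1).
\end{equation}
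Terms with $j/m=a_c$ carry weight $\frac12$. For each $m$ there are $O(m)$ admissible $j$, so the series converges absolutely. It is an almost periodic function of $1/h=(3\pi Z/2q)^{1/3}$ with mean zero. Since $\Psi=2Z^2h^2\Sigma$, it defines $\mathcal A$.

To see that $\mathcal A\not\equiv0$, we show that the smallest frequency occurs only once. Concavity gives $S_0(\lambda)+\frac32\lambda\le S_0(0)$, and hence
\[
mS_0(0)\le A_{mj}\le\tfrac23jS_0(0).
\]
If some pair $(2i,j)$ is admissible, then so is $(2i-1,3i-1)$. The smallest admissible $m_0$ is therefore odd, and $j_0=(3m_0+1)/2$ is admissible with it. Thus $A_{m_0j_0}\le(m_0+\frac13)S_0(0)$. Every other pair has either $m\ge m_0+1$, or $m=m_0$ and $j>j_0$. In both cases its frequency is strictly larger.

A nonzero almost periodic function of mean zero has a positive upper limit and a negative lower limit at infinity. The function $\mathcal A$ is uniformly continuous and the gaps between the numbers $Z^{1/3}$ tend to zero. The same therefore holds along integer $Z$.\qed

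\end{document}
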